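# Iterated Coulomb repulsion: hyperuniformity and optimal quadrature at every stable equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study what happens when Coulomb repulsion is applied to a sample repeatedly, until the points stop moving. For almost every initial sample, the limit is a stable equilibrium of the Coulomb energy. We prove that *every* stable equilibrium, on any closed manifold and for any positive Lipschitz target density, integrates functions with two derivatives at the optimal deterministic rate $N^{-2/d}$. In Euclidean space, every stationary point process made of stable equilibria is hyperuniform when $d\le4$. When $d\le3$, its number variance is of surface order, the smallest possible. On the two-dimensional sphere, every local minimizer of the logarithmic energy has $L^2$ discrepancy of the optimal order $N^{-3/4}$. Among separated equilibria, dimension four is critical: for $d\geq5$, repulsion can turn an exact quadrature rule into one that is worse than crude Monte Carlo.

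## 1. Introduction

An average over $N$ independent points approximates an integral with a variance of order $1/N$. One way to do better is to make the points repel each other. Determinantal point processes achieve this at a high sampling cost (Bardenet and Hardy, 2020). More generally, one looks for *hyperuniform* point processes, whose counts in large balls have a variance negligible compared with the volume; see Lachièze-Rey (2025) for a survey. Such processes can be built from fair partitions of space (Klatt et al., 2025; Lotz and Klatt, 2026). It is much less clear when they emerge by themselves from a simple dynamics, as the experiments of Klatt et al. (2019) on Lloyd's algorithm suggest they may.

Hawat et al. (2023) proposed to move every point by one small step along the Coulomb force exerted by the others. They showed that this lowers the variance of smooth linear statistics of a Poisson process. They set the analysis of iterative schemes aside, and conjectured that repulsion is universal, meaning that it helps whatever the input.

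The iterated scheme, with forces recomputed at each step, has a long practical history. It produces the "glass" initial conditions of cosmological simulations (Baugh et al., 1995; White, 1996), and it underlies electrostatic halftoning (Schmaltz et al., 2010). It is also how approximate Fekete points are computed. The difficulty is that the energy is not convex, and the iteration ends at an unknown local minimum.

The existing theory concerns global minimizers and Gibbs measures. Global minimizers are separated, by an argument of Lieb (see Lewin, 2022), and equidistributed down to the microscopic scale (Rota Nodari and Serfaty, 2015; Petrache and Rota Nodari, 2018; Armstrong and Serfaty, 2021). These proofs compare the minimizer with a distant competitor, which a local minimum does not allow. At positive temperature, Serfaty (2023) bounds the fluctuations of smooth statistics, and the planar gas is hyperuniform (Leblé, 2021; see also Lachièze-Rey, 2026). On the sphere, Marzo and Mas (2021) bound the discrepancy of global minimizers. The optimal quadrature rates observed numerically by Brauchart et al. (2014) have, to our knowledge, not been proved.

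We show that the local minimum reached does not matter. The proof has three steps.

1. The Coulomb potential is harmonic, so the diagonal blocks of the Hessian have a known trace. Stability then forces the points apart.
2. If the points are separated and the force vanishes at each of them, the electric field is uniformly small everywhere. This estimate replaces the comparison with a competitor.
3. Balance of forces makes the field a divergence, which gains one more order.

The third step is a zero-temperature form of the Ward identity used by Leblé and Serfaty (2018), Bauerschmidt et al. (2019) and Serfaty (2023). Its physical content goes back to the momentum conservation argument of Zel'dovich (1965). Harmonicity of the logarithmic energy was exploited earlier by Beltrán (2013).

Section 2 fixes notation. Section 3 defines the iteration and states the main results. Section 4 applies them to numerical integration, and Section 5 shows where universality ends. Section 6 lists open questions. The proofs are in Appendix A.

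## 2. Point processes and Coulomb potentials

Throughout, $d\geq2$, $B_R$ is the centered ball of radius $R$ in $\mathbb R^d$, and $\kappa_d$ is the volume of $B_1$.

### 2.1 Hyperuniformity

A stationary point process $\mathcal X$ of $\mathbb R^d$ with locally finite second moments has a spectral measure $S$, defined by
$$\operatorname{Var}\Big[\sum_{x\in\mathcal X}f(x)\Big]=\int|\hat f|^2\,dS,\qquad \hat f(k)=\int f(x)e^{-ik\cdot x}dx .$$
It is *hyperuniform* if $\operatorname{Var}[\mathcal X(B_R)]=o(R^d)$. This variance is never $o(R^{d-1})$ (Beck, 1987). A configuration is *$\sigma$-separated* if its points are at mutual distance at least $\sigma$.

### 2.2 The Green function

Let $\gamma$ be the Euclidean Coulomb potential, with $\gamma'(r)=-r^{1-d}/(d\kappa_d)$. Thus $\gamma(r)$ is a multiple of $r^{2-d}$ if $d\geq3$, and of $-\log r$ if $d=2$.

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d$ and volume one. Its Green function is the symmetric solution of $-\Delta_xG(x,y)=\delta_y-1$ with zero mean. It is smooth off the diagonal and bounded below. Hadamard's parametrix (Hörmander, 1985, §17.4) gives $r_M>0$, smaller than the injectivity radius, such that for $r=\operatorname{dist}(x,y)\le r_M$,
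$$|G-\gamma(r)|+|\nabla_x(G-\gamma(r))|\le Cr^{2-d},\qquad |\nabla_x\nabla_y(G-\gamma(r))|\le Cr^{1-d}.\tag{1}$$

We fix a Lipschitz probability density $p>0$ on $M$, the *target*. Constants may depend on $M$, $p$ and the separation parameter $\sigma$, but never on $N$ or on the configuration.

## 3. Iterated repulsion

### 3.1 The operator

Let $\mathsf X=(x_1,\dots,x_N)$ be $N\geq 2$ distinct points of $M$. Write $\mu=N^{-1}\sum_i\delta_{x_i}$ and $h=N^{-1/d}$. The energy of $\mathsf X$ is
$$H(\mathsf X)=\frac1N\sum_{i<j}G(x_i,x_j)-\sum_i\int G(x_i,y)p(y)\,dy .$$
For $p=1$, this is the Green energy studied by Beltrán et al. (2019). Let $u$ be the zero-mean solution of $-\Delta u=\mu-p$, and put $u_i=u-N^{-1}G(\cdot,x_i)$. The force on $x_i$ and the repulsion operator are
$$F_i=-\nabla_{x_i}H=-\nabla u_i(x_i),\qquad \Pi_\varepsilon\mathsf X=\big(\exp_{x_i}(\varepsilon F_i)\big)_{i\le N}.$$
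On the flat torus with $p=1$, this is the periodic version of the operator of Hawat et al., with step $\varepsilon/(d\kappa_dN)$. The *repulsion flow* is $\dot x_i=F_i$.

We call $\mathsf X$ an *equilibrium* if all the forces vanish. It is *stable* if, in addition, the Hessian of $H$ is nonnegative. Local minimizers are stable equilibria.

There is a parallel notion in infinite volume. A locally finite set $\mathsf X\subset\mathbb R^d$ is an *equilibrium* if there is a function $u$ such that
$$-\Delta u=\sum_{x\in\mathsf X}\delta_x-1,\qquad \int_{B_R}|\nabla u|=o(R^{d+1}),\qquad \nabla u_x(x)=0\ \text{ for all }x\in\mathsf X,$$
where $u_x=u-\gamma(|\cdot-x|)$. The growth condition holds almost surely whenever $\nabla u$ is a stationary integrable random field. The equilibrium is *stable* if, for all distinct $x,y\in\mathsf X$,
$$\begin{pmatrix}\nabla^2u_x(x)&-\nabla^2\gamma(x-y)\\-\nabla^2\gamma(x-y)&\nabla^2u_y(y)\end{pmatrix}\geq0 .$$
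Here $\gamma$ is viewed as a radial function. This only asks for stability under displacements of two points.

### 3.2 Properties of the iteration

The first proposition applies standard facts about gradient methods (Absil et al., 2005; Lee et al., 2019).

**Proposition 3.1 (Convergence).** *Let $M$ and $p$ be real-analytic. For almost every initial configuration, the repulsion flow converges to a stable equilibrium. For each $N$ and $E$ there is $\varepsilon_*>0$ such that, if $0<\varepsilon\le\varepsilon_*$, the same holds for the iterates $\Pi_\varepsilon^n\mathsf X$, for almost every $\mathsf X$ with $H(\mathsf X)\le E$.*

**Proposition 3.2 (Separation).** *There is $\sigma_0=\sigma_0(M,p)>0$ such that every stable equilibrium on $M$ is $\sigma_0h$-separated. In $\mathbb R^d$, distinct points of a stable equilibrium satisfy $\kappa_d|x-y|^d\geq2(d-1)/d$.*

Say that a configuration on $M$ is *$\sigma$-settled* if it is $\sigma h$-separated and $|F_i|\le h^2$ for all $i$. In the setting of Proposition 3.1, the iterates are $(\sigma_0/2)$-settled after finitely many steps. Testing this takes $O(N^2)$ pair evaluations, like one step.

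### 3.3 Main results

**Theorem 3.3 (Optimal quadrature).** *Every $\sigma$-settled configuration on $M$, and in particular every stable equilibrium, has the following properties.*

*(i) For every $q\in(d/2,\infty]$ and every $f\in W^{2,q}(M)$,*
$$\Big|\frac1N\sum_if(x_i)-\int fp\Big|\le C_q\,N^{-2/d}\,\|f\|_{W^{2,q}} .$$

*(ii) Every ball of radius $Ch$ contains a point. For every Borel set $A$,*
$$\Big|\mu(A)-\int_Ap\Big|\le C\operatorname{vol}\{x:\operatorname{dist}(x,\partial A)\le3h\}.$$

*(iii) $H(\mathsf X)\le\min H+CN^{1-2/d}$.*

**Theorem 3.4 (Hyperuniformity).** *Let $\mathcal X$ be a stationary point process of $\mathbb R^d$ that is almost surely a $\sigma$-separated equilibrium, for instance a stable one. Then $\mathcal X$ has intensity one, and*
$$\int_{|k|\le1}|k|^{-4}\,S(dk)\le C(d,\sigma).\tag{2}$$
*Consequently,*
$$\operatorname{Var}[\mathcal X(B_R)]\le C(d,\sigma)R^{d-1}\ \text{ for all }R\geq1\quad(d=2,3),\qquad \operatorname{Var}[\mathcal X(B_R)]=o(R^{2d-4})\quad(d\geq4).$$
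*In particular, $\mathcal X$ is hyperuniform if $d\le4$. The same conclusions hold for every limit in distribution of such processes with a common $\sigma$.*

Together, these results describe the output of the iteration.

**Corollary 3.5 (Universality).** *Draw $N$ points on the unit flat torus from any law with a density, and run the repulsion flow with $p=1$ to its limit. Dilate the result by $N^{1/d}$, extend it periodically, and shift it uniformly. The resulting process $\mathcal X_N$ satisfies the conclusions of Theorem 3.4, with $C$ depending only on $d$. The sequence $(\mathcal X_N)$ is tight, and its limit points are hyperuniform if $d\le4$, with surface-order variance if $d\le3$.*

**Remark 3.6.** No rule with $N$ nodes has a worst-case error of smaller order than in Theorem 3.3(i) (Bakhvalov, 1959). Some hypothesis such as stability is needed. For $p=1$, equally spaced points on a coordinate circle of the torus form an equilibrium, and they do not even equidistribute.

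**Remark 3.7.** The threshold $d\le4$ also appears in Lotz and Klatt (2026), for centroids of fair partitions. There the cancellation of mass and dipole moment is built into the construction. Here it comes from the balance of forces.

## 4. Application to numerical integration

Take the limit configuration of Corollary 3.5 on the unit torus, and an independent uniform shift $U$. The estimator
$$\widehat I(f)=\frac1N\sum_if(x_i+U)$$
is unbiased for every integrable $f$.

**Corollary 4.1.** *Let $d\in\{2,3\}$. Whatever the density of the initial sample, $\operatorname{Var}[\widehat I(f)]\le CN^{-4/d}\|f\|_{H^2}^2$. If $f$ is the indicator of a ball of radius less than $1/2$, then $\operatorname{Var}[\widehat I(f)]\le CN^{-1-1/d}$.*

The first bound is Theorem 3.3(i) with $q=2$, and the second is Theorem 3.4 after rescaling. Both improve on the Monte Carlo rate.

**Remark 4.2.** Hawat et al. also state a rate $\rho^{-1-1/(d-1)+o(1)}$ for a single step at intensity $\rho$. Its derivation treats the moments of the force as independent of $\rho$, whereas the force scales like $\rho^{(d-1)/d}$. We therefore do not use that rate as a benchmark.

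On $\mathbb S^2$, the Green function is an affine function of $\log|x-y|$. For $p=1$, the minimizers of $H$ are the elliptic Fekete points of Smale's seventh problem.

**Corollary 4.3.** *Every local minimizer of $\sum_{i<j}\log(1/|x_i-x_j|)$ on $(\mathbb S^2)^N$ has energy within $O(N)$ of the minimum. Its worst-case integration error on the unit ball of $H^s(\mathbb S^2)$ is $O(N^{-s/2})$ for each $1<s\le2$. Its spherical cap discrepancy is $O(N^{-3/4})$ in $L^2$ and $O(N^{-1/2})$ in the supremum norm.*

Theorem 3.3 gives the energy bound, the supremum bound and the case $s=2$. The rest follows from two published facts. First, the rate $N^{-s/2}$ in $H^s(\mathbb S^2)$ implies the rate $N^{-s'/2}$ in $H^{s'}(\mathbb S^2)$ for $1<s'<s$ (Brauchart et al., 2014). Second, the $L^2$ cap discrepancy is comparable to the worst-case error in $H^{3/2}(\mathbb S^2)$ (Brauchart and Dick, 2013). The order $N^{-3/4}$ is optimal (Beck, 1984).

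## 5. The limits of universality

Repulsion does not improve every input, and the exponent $4$ in (2) cannot be raised.

**Theorem 5.1.** *Let $d\geq2$, let $M$ be the unit flat torus, $p=1$ and $f(x)=\sin(2\pi x_d)$. There are $c,\sigma>0$ and an integer $\ell$ with the following property. For each multiple $n$ of $4$, there is a configuration $\mathsf X$ of $N=\ell^{d-1}n^d$ points such that, for all $\varepsilon\in(0,1]$:*

*(i) $\mathsf X$ integrates exactly all trigonometric polynomials of degree less than $n$ in each variable;*

*(ii) the error of $\Pi_\varepsilon\mathsf X$ on $f$ is at least $c\varepsilon N^{-2/d}$;*

*(iii) the iterates $\Pi_\varepsilon^t\mathsf X$ converge, as $t\to\infty$, to a $\sigma h$-separated equilibrium whose error on $f$ is at least $cN^{-2/d}$.*

*Moreover, some stationary process of separated equilibria in $\mathbb R^d$ satisfies $\operatorname{Var}[\mathcal X(B_R)]\geq cR^{2d-4}/\log^2R$ along a sequence $R\to\infty$. For $d\geq5$, it is not hyperuniform.*

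After a uniform shift, one step thus raises the variance from zero to a positive value, in every dimension. For $d\geq5$, the variance $N^{-4/d}$ reached by the iteration exceeds that of crude Monte Carlo.

## 6. Conclusion

Coulomb repulsion, run to convergence, gives estimates that do not depend on the input or on the local minimum it reaches. Stationary processes of separated equilibria are all hyperuniform if and only if $d\le4$.

Three questions remain open. We do not bound the number of steps, and Corollary 3.5 lets time go to infinity before $N$. We do not claim that the equilibria of Theorem 5.1 are stable, so the case of stable equilibria in dimension $d\geq5$ is undecided. Finally, simulations started from independent points suggest a structure factor of order $|k|^4$. This is stronger than (2), and would require a decorrelation estimate for the particular equilibrium that the flow selects.

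## Appendix A. Proofs

### A.1 Proofs of Propositions 3.1 and 3.2

*Proof of Proposition 3.1.* The energy is analytic away from collisions and tends to $+\infty$ at collisions. Hence $\{H\le E\}$ is a compact set on which $H$ is analytic. For small $\varepsilon$, the map $\Pi_\varepsilon$ is a local diffeomorphism near this set, and there
$$H(\Pi_\varepsilon\mathsf X)\le H(\mathsf X)-\tfrac\varepsilon2|\nabla H(\mathsf X)|^2 .$$
Let $H_n$ be the energy of the $n$-th iterate, and $H_*$ its limit. Near an accumulation point of the orbit, the Łojasiewicz inequality gives $|\nabla H|\geq c|H-H_*|^{1-\alpha}$ for some $\alpha\in(0,1)$. By concavity, the length $\varepsilon|\nabla H|$ of a step taken there is at most
$$C\big[(H_n-H_*)^\alpha-(H_{n+1}-H_*)^\alpha\big].$$
These bounds telescope. Once the orbit is close enough to the accumulation point, it therefore stays nearby and has finite length. It converges to an equilibrium.

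At an unstable equilibrium, $D\Pi_\varepsilon=I-\varepsilon\nabla^2H$ has an eigenvalue larger than one. By the center-stable manifold theorem (Shub, 1987, Theorem III.7), this equilibrium has a neighborhood such that the points whose forward orbit never leaves it form a null set. Countably many such neighborhoods cover the unstable equilibria. Preimages of null sets under local diffeomorphisms are null, so almost no orbit converges to an unstable equilibrium.

For the flow, use the same argument with its time-one map. ∎

*Proof of Proposition 3.2.* The Hessian of $H$ has diagonal blocks $A_i=\nabla^2u_i(x_i)$ and off-diagonal blocks $B_{ij}=N^{-1}\nabla_x\nabla_yG(x_i,x_j)$. Near $x_i$, we have $\Delta u_i=p-1/N$. So $A_i$ is nonnegative with trace at most $\max p$. Testing the Hessian on displacements $(e,\pm e')$ of the pair $(x_i,x_j)$, with unit vectors $e,e'$, gives
$$2|B_{ij}(e,e')|\le A_i(e,e)+A_j(e',e')\le2\max p .\tag{3}$$
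Suppose $r=\operatorname{dist}(x_i,x_j)\le r_M$, and take $e,e'$ along the geodesic joining the two points. By (1),
$$\frac{d-1}{d\kappa_d}r^{-d}-Cr^{1-d}\le N\max p .$$
Thus either $r$ exceeds a constant or $r\geq ch$. Since $h\le1$, the first claim follows.

In $\mathbb R^d$, the diagonal blocks have trace one. The absolute values of the eigenvalues of $\nabla^2\gamma(x-y)$ add up to $2(d-1)/(d\kappa_d|x-y|^d)$. Sum the first inequality in (3) over an orthonormal eigenbasis, with $e'=e$. ∎

### A.2 Smearing the charges

Let $\mathsf X$ be $\sigma$-settled. We remove the singularities of $u$, in the spirit of Rougerie and Serfaty (2016).

Set $r_0=\min(\sigma,r_M,1)h/8$ and $D_i=B(x_i,r_0)$. The balls $B(x_i,4r_0)$ are disjoint. In each of them we use normal coordinates $y$, and write $r=|y|$ and $\Delta_0$ for the Euclidean Laplacian. Let $\chi=\chi_0(r/r_0)$, where $\chi_0$ is a fixed smooth cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

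Write $G_i=G(\cdot,x_i)$, and let $c_i$ be the value of $G_i$ at some point of $\partial D_i$. Define
$$s_i=N^{-1}\chi\,(G_i-c_i),\qquad v=u-\sum_is_i,\qquad \nu_i=N^{-1}\delta_{x_i}+\Delta s_i .$$
Then
$$-\Delta v=\sum_i\nu_i-p,\qquad \nu_i=N^{-1}\big[\chi+2\nabla\chi\cdot\nabla G_i+(G_i-c_i)\Delta\chi\big].\tag{4}$$
The function $\nu_i$ is smooth, supported in $\overline{D_i}$, and has integral $1/N$. In particular $v\in C^2$. On $B(x_i,4r_0)$,
$$v=u_i+w_i+c_i/N,\qquad w_i=N^{-1}(1-\chi)(G_i-c_i).\tag{5}$$
Hence $|\nabla v(x_i)|=|F_i|\le h^2$. By (1), $|\nabla w_i|\le Ch$ on this ball.

On the annulus $r_0/2\le r\le r_0$, integrating the gradient bound in (1) gives
$$G_i-c_i=\gamma(r)-\gamma(r_0)+O(h^{3-d}).$$
Define the radial functions
$$\nu^\circ=N^{-1}\big[2\nabla\chi\cdot\nabla\gamma+(\gamma-\gamma(r_0))\Delta_0\chi\big],\qquad w^\circ=N^{-1}(1-\chi)(\gamma-\gamma(r_0)).$$
Since $N^{-1}=h^d$, we obtain on $D_i$
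$$|\nu^\circ|\le C,\qquad \nu_i=\nu^\circ+O(h),\qquad \nabla w_i=\nabla w^\circ+O(h^2).\tag{6}$$
Finally, $|s_i|\le CN^{-1}(|\gamma(r)-\gamma(r_0)|+r^{2-d})$ on $D_i$. Integration yields
$$\Big\|\sum_is_i\Big\|_{L^{q'}}\le C_qh^2\qquad\text{for }q\in(d/2,\infty],\quad \tfrac1q+\tfrac1{q'}=1.\tag{7}$$

### A.3 The field is uniformly small

The next lemma is the key estimate. We state it for both settings.

**Lemma A.1.** *Let $M$ be a closed manifold or $\mathbb R^d$, let $h\in(0,1]$, and let $v\in C^2(M)$ satisfy $|\Delta v|\le\Lambda$. If $M=\mathbb R^d$, assume that $\nabla v(x)=o(|x|)$. Let $Z\subset M$ and $a>0$. Suppose that $|\nabla v|\le h$ on $Z$, and that $\Delta v\geq a$ at every point at distance at least $h$ from $Z$. Then $|\nabla v|\le C(M,a,\Lambda)\,h$ everywhere.*

*Proof.* Fix $z\in M$, and a number $K\geq2$ to be chosen later. Constants in this proof do not depend on $K$. Let $x_0$ maximize $|\nabla v(x)|-\operatorname{dist}(x,z)/K$, and put $m=|\nabla v(x_0)|$. Then
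$$m\geq|\nabla v(z)|,\qquad |\nabla v(x)|\le m+\operatorname{dist}(x,x_0)/K\quad\text{for all }x.$$
It suffices to bound $m$, and we may assume $m>h$. If $M$ is closed, Green's formula also gives $m\le C$.

Let $D=B(x_0,Km)$. We have $|\nabla v|\le2m$ on $D$, and $|\nabla v|\le3m$ on $B(x_0,2Km)$. Apply the interior $W^{2,q}$ estimate (Gilbarg and Trudinger, 2001, Theorem 9.11) and Morrey's inequality on balls of radius comparable to $m$. This gives a constant $C_1\geq1$ such that, for $x\in D$ and $\operatorname{dist}(x,x')\le m$,
$$\big||\nabla v(x)|-|\nabla v(x')|\big|\le C_1\big(m\operatorname{dist}(x,x')\big)^{1/2},\qquad \int_{B(x,m)}|\nabla^2v|\le C_1m^d.\tag{8}$$

Put $\delta=(1+C_1)(h/m)^{1/2}$. If $\delta\geq1/4$, we are done, so assume $\delta<1/4$. By (8), $|\nabla v|\le\delta m$ at the points of $D$ within distance $h$ of $Z$. Therefore
$$\Delta v\geq a\quad\text{on }D\cap\{|\nabla v|>\delta m\}.$$

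Let $\theta(t)$ equal $0$ for $t\le\delta m$, equal $1$ for $t\geq m/2$, and be affine in $\log t$ in between. Then $t\theta'(t)\le1/\log(1/(2\delta))$. Define also
$$\varphi(x)=\big(e^{-a\operatorname{dist}(x,x_0)/(4m)}-e^{-aK/4}\big)_+ .$$
This function vanishes outside $D$, and $|\nabla\varphi||\nabla v|\le\frac a2(\varphi+e^{-aK/4})$ almost everywhere on $D$.

Write $\theta$ for $\theta(|\nabla v|)$. The divergence of the Lipschitz vector field $\varphi\theta\nabla v$ integrates to zero. Hence
$$a\int\varphi\theta\le\int\varphi\theta\,\Delta v\le\frac a2\int\varphi\theta+\frac a2e^{-aK/4}\operatorname{vol}(D)+\frac1{\log(1/(2\delta))}\int_D|\nabla^2v| .$$
Both $\operatorname{vol}(D)$ and $\int_D|\nabla^2v|$ are at most $CK^dm^d$. By (8), $\theta=1$ on $B(x_0,m/(4C_1^2))$. So $\int\varphi\theta\geq cm^d$ for all large $K$. We obtain
$$c\le CK^de^{-aK/4}+\frac{CK^d}{\log(1/(2\delta))}.$$
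Fix $K$ so large that the first term on the right is at most $c/2$. Then $\delta$ is bounded below by a positive constant, which means $m\le Ch$. ∎

By (4) and (6), $\Delta v$ is bounded, and it equals $p$ outside the balls $D_i$. The lemma applies with $Z=\mathsf X$ and $a=\min p$, and gives
$$\|\nabla v\|_\infty\le Ch.\tag{9}$$

### A.4 Balance of forces

We first show that the net force on each smeared charge is one order smaller than (9) suggests.

**Lemma A.2.** *In normal coordinates at $x_i$, we have $\big|\int_{D_i}\nu_i\,\partial_bv\,dy\big|\le Ch^{d+2}$ for $b=1,\dots,d$.*

*Proof.* By (5) and (9), $|\nabla u_i|\le Ch$ on $B(x_i,4r_0)$. On that ball $\Delta u_i=p-1/N$ is Lipschitz. The scaled interior Schauder estimate gives $|\nabla^2u_i|\le C$ on $B(x_i,2r_0)$.

In normal coordinates, $\Delta-\Delta_0=O(r^2)\partial^2+O(r)\partial$. Hence $\Delta_0u_i=p(x_i)+O(h)$ on $B(x_i,2r_0)$. Let $e$ be the Newtonian potential of this $O(h)$ remainder, restricted to that ball. Then $|\nabla e|\le Ch^2$ there, and
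$$u_i=p(x_i)\frac{|y|^2}{2d}+\eta+e,\qquad \Delta_0\eta=0 .$$
Moreover, $|\nabla\eta(0)|\le|F_i|+|\nabla e(0)|\le Ch^2$.

By (5), (6) and (9), up to an error $O(h^{d+2})$, the integral in the statement equals
$$\int\nu^\circ\,\partial_b\Big(p(x_i)\frac{|y|^2}{2d}+w^\circ+\eta\Big)dy .$$
The first two terms give odd integrands and contribute zero. By the mean value property, the third gives $\partial_b\eta(0)\int\nu^\circ=O(h^{d+2})$. ∎

**Lemma A.3.** *For every smooth $f$, we have $\big|\int\nabla v\cdot\nabla f\big|\le Ch^2\|f\|_{W^{2,1}}$.*

*Proof.* Let $g$ be the metric, and consider the Maxwell stress tensor $T=\nabla v\otimes\nabla v-\frac12|\nabla v|^2g$. It satisfies $\operatorname{div}T=\Delta v\,\nabla v$. By (4), for every Lipschitz vector field $\psi$,
$$\int p\,\nabla v\cdot\psi=-\int T:\nabla\psi+\sum_i\int_{D_i}\nu_i\,\nabla v\cdot\psi .\tag{10}$$
By (9), the first term is at most $Ch^2\int|\nabla\psi|$ in absolute value.

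In $D_i$, write $\nabla v\cdot\psi\,dx=\sum_b\partial_bv\,\tilde\psi^b\,dy$, where $\tilde\psi^b=\sqrt{\det g}\,\psi^b$. Let $\bar\psi^b$ be the Euclidean mean of $\tilde\psi^b$ on $D_i$. We use $|\nu_i\nabla v|\le Ch$, Lemma A.2, and the Poincaré inequality on a ball of radius $r_0$. They give
$$\Big|\int_{D_i}\nu_i\nabla v\cdot\psi\Big|\le Ch\int_{D_i}|\tilde\psi-\bar\psi|\,dy+Ch^{d+2}|\bar\psi|\le Ch^2\int_{D_i}\big(|\nabla\psi|+|\psi|\big).$$
Sum over the disjoint balls and take $\psi=\nabla f/p$. ∎

### A.5 Proof of Theorem 3.3

(i) For smooth $f$,
$$\int f\,d\mu-\int fp=-\int u\,\Delta f=\int\nabla v\cdot\nabla f-\int\Big(\sum_is_i\Big)\Delta f .$$
Apply Lemma A.3 and (7). Density extends the bound to $W^{2,q}$ for finite $q>d/2$, and the case $q=\infty$ follows.

(ii) For Lipschitz $f$, equations (4) and (9), together with $\int\nu_i=1/N$ and $|\nu_i|\le C$, give
$$\Big|\int f\,d\mu-\int fp\Big|\le Ch\int|\nabla f|+Ch^d\sum_i\operatorname*{osc}_{D_i}f .\tag{11}$$
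Suppose that $B(x,2R)$ contains no point, with $h\le R\le\operatorname{diam}M$. Take $f=(R-\operatorname{dist}(\cdot,x))_+$. It vanishes on every $D_i$, so (11) gives $R^{d+1}\le ChR^d$. This proves the covering bound.

For a Borel set $A\neq M$, take $f=\min(1,\operatorname{dist}(\cdot,A^c)/h)$. It agrees with $\mathbf 1_A$ at distance more than $h$ from $\partial A$. Let $V$ be the volume of the $3h$-neighborhood of $\partial A$. At most $CVh^{-d}$ of the disjoint balls $D_i$ come within distance $h$ of $\partial A$. Hence the right side of (11) is at most $CV$. So is the change in the left side when $f$ is replaced by $\mathbf 1_A$.

(iii) Let $I=\iint G(x,y)p(x)p(y)\,dx\,dy$. Expanding the definitions gives
$$\frac2NH(\mathsf X)+I=\frac1N\sum_iu_i(x_i)-\int up .$$
By (5) and (1), $u_i(x_i)=v(x_i)-c_i/N=v(x_i)-\gamma(h)/N+O(h^2)$. By (7), $\int up=\int vp+O(h^2)$. By (9) and (11), $\int v\,d\mu-\int vp=O(h^2)$. Therefore
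$$\frac2NH(\mathsf X)+I=-\frac{\gamma(h)}N+O(h^2).$$
A global minimizer is a stable equilibrium, so it satisfies the same expansion. Subtracting the two gives (iii). ∎

### A.6 Proofs of Theorem 3.4 and Corollary 3.5

*Step 1: a deterministic inequality.* Let $\mathsf X$ be a $\sigma$-separated equilibrium of $\mathbb R^d$. Repeat Section A.2 with $h$, $p$ and $N^{-1}$ replaced by $1$, with $G$ replaced by $\gamma$, and with $r_0=\min(\sigma,1)/8$. Each smeared charge is now exactly a translate of the radial function $\nu^\circ$, which has integral one. Thus
$$-\Delta v=Y:=\sum_{x\in\mathsf X}\nu^\circ(\cdot-x)-1,$$
and $Y$ is bounded.

The smearing changes the average of $|\nabla u|$ over a large ball by a bounded amount. Also, since $\Delta v$ is bounded, $|\nabla v(x)|$ is at most $Ct$ plus the average of $|\nabla v|$ over $B(x,t)$, for any $t>0$. Take $t=\tau|x|$, let $|x|\to\infty$, and then let $\tau\to0$. The growth condition gives $\nabla v(x)=o(|x|)$. Lemma A.1 then gives $|\nabla v|\le C(d,\sigma)$.

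In the proof of Lemma A.2, all error terms are now zero. The net force on each smeared charge therefore vanishes. Identity (10) with $\psi=\nabla f$, followed by the Poincaré inequality, gives
$$\Big|\int fY\Big|\le C\int|\nabla^2f|\qquad\text{for all }f\in C_c^\infty(\mathbb R^d).\tag{12}$$

Both (12) and $\sigma$-separation are closed conditions for the vague topology. They therefore hold almost surely for limits in distribution. The remaining steps use only these two properties and stationarity.

*Step 2: low frequencies.* By (12) and the Hahn–Banach theorem, each realization admits a matrix field $\Theta$ with $|\Theta|\le C$ and $\int fY=\int\nabla^2f:\Theta$ for all $f\in C_c^\infty$.

Let $f$ be supported in $B_A$, and set $\Psi(y)=\int f(x-y)Y(x)\,dx$. On $B_R$, the function $\Psi$ depends only on $\Theta\mathbf 1_{B_{R+A}}$. Plancherel's theorem gives
$$\int_{B_R}|\Psi|^2\le C\operatorname{vol}(B_{R+A})\,\sup_k|k|^4|\hat f(k)|^2 .$$
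This inequality does not involve $\Theta$. Take expectations, use stationarity, divide by $\operatorname{vol}(B_R)$, and let $R\to\infty$. With $\rho$ the intensity, we obtain
$$\int|\hat f|^2|\widehat{\nu^\circ}|^2\,dS+(\rho-1)^2|\hat f(0)|^2\le C\sup_k|k|^4|\hat f(k)|^2 .$$
By density, this extends to Schwartz functions. Choose $\hat f(k)=e^{-|k|^2}/(|k|^2+\tau)$ and let $\tau\downarrow0$. We get $\rho=1$ and $\int_{|k|\le k_0}|k|^{-4}dS\le C$, where $k_0=k_0(d,\sigma)$ is such that $|\widehat{\nu^\circ}|\geq1/2$ on $B_{k_0}$.

*Step 3: high frequencies.* Fix $\phi\in C_c^\infty$ with $|\hat\phi|\geq1$ on $B_1$. For $t\geq1$, the sum $\sum_{x\in\mathcal X}|\phi(tx)|$ is bounded by a constant, by separation. Its mean is at most $Ct^{-d}$. Hence
$$t^{-2d}S(B_t)\le\operatorname{Var}\Big[\sum_{x\in\mathcal X}\phi(tx)\Big]\le Ct^{-d},$$
that is, $S(B_t)\le Ct^d$. Together with Step 2, this proves (2). It also gives $\int_{|k|>1}|k|^{-d-1}dS\le C$.

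*Step 4: counts in balls.* We use the classical bound
$$|\widehat{\mathbf 1_{B_R}}(k)|^2\le C\min\big(R^{2d},R^{d-1}|k|^{-d-1}\big).$$
By Step 3, the frequencies $|k|>1$ contribute $O(R^{d-1})$ to the variance. If $d\le3$, then $|k|^{-d-1}\le|k|^{-4}$ for $|k|\le1$, and (2) gives the same bound for the low frequencies. If $d\geq4$, then
$$R^{4-2d}|k|^4|\widehat{\mathbf 1_{B_R}}(k)|^2\le C\min\big((R|k|)^4,(R|k|)^{3-d}\big).$$
The right side is bounded, and tends to zero as $R\to\infty$ for each $k\neq0$. Dominated convergence with respect to the finite measure $\mathbf 1_{|k|\le1}|k|^{-4}S(dk)$ shows that the low frequencies contribute $o(R^{2d-4})$. Since $d-1<2d-4$, Theorem 3.4 is proved. ∎

For Corollary 3.5, Propositions 3.1 and 3.2 show that the limit on the torus is almost surely a $\sigma_0h$-separated equilibrium. On the torus, $G(\cdot,x)-\gamma(|\cdot-x|)$ is smooth near $x$ and even about $x$, so its gradient vanishes at $x$. The dilated periodic extension is therefore a $\sigma_0$-separated equilibrium of $\mathbb R^d$, with a periodic potential. Theorem 3.4 applies, and separation gives tightness. ∎

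### A.7 Proof of Theorem 5.1

We stack identical lattice layers, using two stacking patterns that have different pressures.

*The configuration.* Dilate the torus to side $L=\ell n$, so that the background density is $1/\ell$. For $j\in\mathbb Z$, place a layer $\mathbb Z^{d-1}+\frac12b_je_1$ at height $z_j=\ell j+\zeta_j$. Here $b_j\in\{0,1\}$, the sequences $b$ and $\zeta$ are $n$-periodic, and $\zeta$ has mean zero.

Put $\omega_j=(-1)^{b_{j+1}-b_j}$. Choose $b$ so that $\omega_j=1$ for $0\le j<n/2$ and $\omega_j=-1$ for $n/2\le j<n$. This is possible because $n/2$ is even.

Let $\mathsf X$ be the configuration with $\zeta=0$. Summing first within layers and then over layers shows that its nonzero Fourier modes of degree less than $n$ vanish. This is (i).

*The dynamics.* The configuration is symmetric under the reflection of any horizontal coordinate about any of its points. So the horizontal forces vanish.

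Expand the potential in Fourier series in the horizontal variables. The zero mode is a one-dimensional Coulomb system, and exerts the force $-\zeta_j/\ell$ on each point of layer $j$. The other modes produce a vertical repulsion $\phi_{jk}(|z_j-z_k|)$ between layers $j\neq k$, where
$$\phi_{jk}(t)=\frac12\sum_{m\in\mathbb Z^{d-1}\setminus\{0\}}(-1)^{m_1(b_j-b_k)}e^{-2\pi|m|t}.$$
Define the pressure between layers $j$ and $j+1$ by $P_j(\zeta)=\sum_{k\le j<k'}\phi_{kk'}(z_{k'}-z_k)$. In these units, $\Pi_\varepsilon$ moves each point by $\varepsilon\ell$ times the force. It therefore acts as
$$\zeta\mapsto(1-\varepsilon)\zeta+\varepsilon\Phi(\zeta),\qquad \Phi_j=\ell(P_{j-1}-P_j).$$

Let $\lambda=e^{-2\pi\ell}$. On the set $\{\|\zeta\|_\infty\le1/4\}$, the supremum norm and the Lipschitz constant of $\Phi$ are at most $C\ell\lambda$, uniformly in $n$. Also, $\Phi$ has mean zero. For large $\ell$, the iteration is thus a contraction. It converges to a fixed point $\zeta^*=\Phi(\zeta^*)$ with $\|\zeta^*\|_\infty\le C\ell\lambda$. This is a separated equilibrium.

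*The error.* For $\zeta=0$ and for $\zeta=\zeta^*$, the main contribution to $P_j$ comes from adjacent layers and from the modes $|m|=1$. As $\ell\to\infty$, uniformly in $j$ and $n$,
$$P_j=\lambda\,(d-2+\omega_j)+o(\lambda).$$
Let $f(z)=\sin(2\pi z/L)$, so that $\sum_{j=0}^{n-1}f(\ell j)=0$. Taylor's formula and a summation by parts give, at the fixed point,
$$\sum_{j=0}^{n-1}f(z_j)=\ell\sum_{j=0}^{n-1}P_j\big[f'(\ell j+\ell)-f'(\ell j)\big]+O\Big(\frac{\ell\lambda^2}L\Big)=-\frac{8\pi\ell\lambda}L\,(1+o(1)).$$
Fix $\ell$ large and divide by $n$. The error is at least $cL^{-2}$. Since $L^d=\ell N$, this proves (iii). The same computation with $\zeta=\varepsilon\Phi(0)$ proves (ii).

*The stationary process.* Rescale the equilibrium to unit intensity, extend it periodically, and shift it uniformly. By (iii), its spectral measure has an atom of mass at least $cn^{-4}$ at a frequency of norm comparable to $1/n$.

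Now choose $n=2^j$ at random, for $j\geq2$, with probability proportional to $j^{-2}$. The result is a stationary process of separated equilibria, with a common separation constant and intensity one. Its spectral measure is the corresponding mixture. For $R=c'n$ with $c'$ small, $|\widehat{\mathbf 1_{B_R}}|\geq cR^d$ at the atom above. Hence $\operatorname{Var}[\mathcal X(B_R)]\geq cR^{2d-4}/\log^2R$ for these radii. ∎
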